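\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\En}{\mathsf{E}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\dd}{\mathrm{d}}
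\newcommand{\px}{\partial_x}
\newcommand{\pt}{\partial_t}
\newcommand{\jD}{\langle D\rangle}

\title{Multi-Solitons of Arbitrary Amplitude in the Dynamics of Gravity Water Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Experiments show that well separated solitary water waves travel as if each were alone. In this paper, we prove that such configurations are realized by exact solutions of the two-dimensional irrotational Euler equations in finite depth, under gravity and without surface tension. Given finitely many smooth solitary waves with distinct velocities, we construct a solution that converges exponentially to their sum as time tends to infinity. No condition is imposed on the amplitudes, directions or stability of the waves. This gives a positive answer to a question raised by Ming--Rousset--Tzvetkov, who treated small waves under strong surface tension. We also classify all exponentially converging solutions: they form finite-dimensional manifolds, and for waves of small amplitude there is exactly one. The energy-momentum functional has infinite Morse index in this problem, so the usual constructions do not apply. We use instead the paradifferential propagator method of Shao--Yang, together with an energy modeled on the conservation of wave action.
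\end{abstract}
\maketitle

\section{Introduction}

\subsection{Equations Governing Gravity Water Waves}
Consider a two-dimensional ideal fluid in irrotational motion over a flat bottom, under gravity and without surface tension. We choose units in which the gravity and the undisturbed depth equal $1$. The fluid occupies the region $\{x\in\R,\ -1<y<\eta(t,x)\}$. Its velocity is $\nabla\Phi$, where $\Phi$ is harmonic and $\Phi_y=0$ on the bottom.

Let $\psi$ be the trace of $\Phi$ on the surface. For a solitary wave, $\psi$ has different limits at $\pm\infty$, so we use $v=\px\psi$ as the unknown. We write the Dirichlet--Neumann operator as an operator acting on $v$:
$$
\cH[\eta]v=(\Phi_y-\eta_x\Phi_x)\big|_{y=\eta},\qquad \cH_0:=\cH[0]=-i\tanh D,\qquad D=-i\px .
$$
For $U=(\eta,v)$, set
\begin{equation}\label{GBV}
G(U)=\cH[\eta]v,\qquad B(U)=\frac{G+\eta_xv}{1+\eta_x^2},\qquad V(U)=v-B\eta_x .
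\end{equation}
Then $(V,B)$ is the velocity at the surface. The Zakharov--Craig--Sulem system becomes
\begin{equation}\label{EQ}
\pt U=\cN(U):=\begin{pmatrix}G\\ -\px\eta+\px\, q(\eta_x,v,G)\end{pmatrix},
\qquad q(\eta_x,v,G)=\frac{(G+\eta_xv)^2}{2(1+\eta_x^2)}-\frac{v^2}{2}.
\end{equation}
Throughout, $H^s$ is the Sobolev space of scalar or vector valued functions on $\R$, and $H^\infty=\bigcap_sH^s$.

\subsection{Solitary Waves and the Linear Picture}

\begin{definition}\label{Def_SW}
A \emph{smooth solitary wave} of velocity $c\neq0$ is a solution $Q(x-ct)$ of \eqref{EQ}, with $1+\eta>0$, such that $\eta$ and $\nabla\Phi$ are smooth up to the boundary and are $O(e^{-\kappa|x|})$ together with all their derivatives, for some $\kappa>0$.
\end{definition}

Small solitary waves were constructed by Friedrichs--Hyers \cite{FH} and Beale \cite{Beale}. Amick--Toland \cite{AT} obtained a continuum of large ones, which extends up to the extreme wave with a corner. All solitary waves satisfy $|c|>1$ \cite{KLW}, and are even and exponentially decaying \cite{CS}. Thus Definition \ref{Def_SW} covers the whole continuum, apart from the extreme wave itself.

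The interaction of solitary waves has been studied since the experiments of Russell; see \cite{CGHHS} for measurements and computations. Such studies start from waves that are far apart and regard their superposition as a solution. The KdV approximation justifies this picture for small waves on long but finite time intervals \cite{SW}. To speak of the collision of two given waves, one needs an exact solution that is a pure superposition at infinite time.

Let us fix $N\geq2$ smooth solitary waves $Q_1,\dots,Q_N$, with velocities $c_1<\dots<c_N$ of either sign and a common decay rate $\kappa$. Fix also $x_1,\dots,x_N\in\R$, and set
\begin{equation}\label{Sum}
\xi_j(t)=c_jt+x_j,\quad U_j=Q_j(x-\xi_j(t)),\quad \bar U=(\bar\eta,\bar v)=\sum_{j=1}^NU_j,\quad
\mu_0=\kappa\min_{i\ne j}|c_i-c_j| .
\end{equation}
A subscript $j$ marks a quantity attached to the $j$-th wave. We linearize \eqref{EQ} at this wave in its own frame, and use Alinhac's good unknown $W=(\dot\eta,\dot v-\px(B_j\dot\eta))$. The result is $\pt W=L_jW$, where
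\begin{equation}\label{Lj}
L_jW=\begin{pmatrix}\cH[\eta_j]W_2-\px\big((V_j-c_j)W_1\big)\\ -\px\big((V_j-c_j)W_2+a_jW_1\big)\end{pmatrix},
\qquad a_j=1+(V_j-c_j)\px B_j .
\end{equation}
Eigenfunctions of $L_j$ are always taken in $H^\infty$. We shall prove in Proposition \ref{Dichotomy} that for each $\mu>0$, the number
$$
d(\mu)=\sum_{j=1}^N\#\{\text{eigenvalues of }L_j\text{ with real part}<-\mu\}
$$
is finite, where eigenvalues are counted with algebraic multiplicity. We call $\mu>0$ \emph{nonresonant} if no $L_j$ has an eigenvalue with real part $-\mu$. The resonant values form a discrete subset of $(0,\infty)$.

Formally, the waves interact with strength $e^{-\mu_0t}$, and the linearized flow has $d(\mu)$ modes that decay faster than $e^{-\mu t}$. For $\mu<\mu_0$, one therefore expects a $d(\mu)$-parameter family of solutions approaching $\bar U$ at this rate.

\subsection{The Main Results}

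\begin{theorem}\label{Main1}
Let $Q_1,\dots,Q_N$ be any smooth solitary waves with distinct velocities, and let $\bar U$, $\mu_0$ be as in \eqref{Sum}. For every $\mu\in(0,\mu_0)$, there exist $T>0$ and a solution $U\in C([T,\infty);H^\infty)$ of \eqref{EQ} such that
\begin{equation}\label{Decay}
\|U(t)-\bar U(t)\|_{H^s}\leq C_se^{-\mu t}\qquad\text{for all }t\geq T,\ s\geq0 .
\end{equation}
\end{theorem}

The second theorem describes all such solutions. By a \emph{multi-soliton of rate $\mu>0$} we mean a solution $U\in C([T,\infty);H^{13})$ of \eqref{EQ}, for some $T$, with $\|U(t)-\bar U(t)\|_{H^{13}}=O(e^{-\mu t})$. We have not tried to optimize the index $13$.

\begin{theorem}\label{Main2}
Let $\mu\in(0,\mu_0)$ be nonresonant. There exist $T_0,\varepsilon>0$ and, for each $T\geq T_0$, a family $\{U_{T,b}:b\in\R^{d(\mu)},\,|b|<\varepsilon\}$ of solutions of \eqref{EQ} on $[T,\infty)$, with the following properties:
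\begin{itemize}
\item Each $U_{T,b}$ belongs to $C([T,\infty);H^\infty)$ and satisfies \eqref{Decay}.
\item The map $b\mapsto U_{T,b}(T)$ is a $C^1$ embedding into $H^{11}$. Its image is thus a manifold of dimension $d(\mu)$.
\item If $U$ is any multi-soliton of rate $\mu$, then for every sufficiently large $T$ there is exactly one $b$ such that $U=U_{T,b}$ on $[T,\infty)$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{Cor}
Identify two solutions if they agree for all large $t$. There is exactly one multi-soliton of positive rate if and only if no $L_j$ has an eigenvalue with negative real part. This is the case when all the $Q_j$ belong to the classical family of small solitary waves and have sufficiently small amplitudes.
\end{corollary}

\begin{remark}
The symmetry $(\eta,v)(t)\mapsto(\eta,-v)(-t)$ gives the same statements as $t\to-\infty$. In particular, prescribed small incoming waves determine a unique exponentially converging solution, for both head-on and overtaking collisions.
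\end{remark}

\begin{remark}
Reflection about the crest anticommutes with $L_j$, so the condition in Corollary \ref{Cor} means that no wave has a growing mode. Steep waves are expected to have such modes \cite{Tanaka,Lin}. Theorems \ref{Main1} and \ref{Main2} apply to them as well.
\end{remark}

\subsection{Limitations of the Classical Energy Method}
The construction of multi-solitons for non-integrable equations goes back to Merle \cite{Merle} and Martel \cite{Martel}. It was extended to unstable waves and excited states in \cite{CMM,CM}, and Combet \cite{Combet} classified the multi-solitons of the supercritical gKdV equation. These works concern semilinear equations. They use the fact that the Hessian of the energy-momentum functional is coercive up to finitely many directions.

The result closest to ours is due to Ming--Rousset--Tzvetkov \cite{MRT}. They constructed multi-solitons for water waves with strong surface tension (Bond number larger than $1/3$), out of small waves of depression. The coercivity of the Hessian in codimension two is a main ingredient of their proof. See \cite{Audiard} for a related result on the Euler--Korteweg system.

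In the introduction of \cite{MRT}, the authors raise the possibility of a construction without surface tension, and point out that the Hessian then has infinitely many negative directions. Indeed, far from the wave its symbol is
$$
\begin{pmatrix}1&-c\\-c&\xi^{-1}\tanh\xi\end{pmatrix},
$$
which has negative determinant at \emph{every} frequency, since $|c|>1$.

Pego--Sun \cite{PS} proved linear stability of a single small gravity wave by means of exponential weights. Weights were also used by Mizumachi \cite{Mizumachi} to construct multi-solitons of small amplitude for the Fermi--Pasta--Ulam lattice, whose Hessian is similarly indefinite. Both arguments rely on the KdV limit, and on a lattice there is no loss of derivatives. To our knowledge, no multi-soliton of \eqref{EQ} was previously known, even for two small waves.

\subsection{Idea of the Proof}
We follow the \emph{paradifferential propagator method}, which Shao--Yang \cite{SY} introduced to construct invariant manifolds near a cylindrical capillary jet. (See \cite{SZ} for another approach to invariant manifolds of quasilinear equations.) One paralinearizes the equation, solves the paradifferential part by a propagator that depends on the unknown, and inserts the remainder into a twisted Duhamel formula. Changing the coefficients of the propagator costs derivatives, but the smoothing remainder pays for them, so that a Lyapunov--Perron argument closes.

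In \cite{SY} the background is constant, and a Fourier projection separates the hyperbolic modes. Our background is large and depends on both $t$ and $x$. The method is adapted in three steps.

\subsubsection{Paralinearization}
In Section \ref{Sec3} we bring \eqref{EQ} to the form
$$
\pt W=A(t)W+\Gamma_{p(t,W)}W+R(t,W).
$$
Here $A(t)$ is essentially the linearization at $\bar U$, the operator $\Gamma_p$ is paradifferential with small coefficients, and $R$ gains two derivatives.

\subsubsection{Wave Action and the Propagator}
The usual energy estimate allows the propagator to grow like $e^{C|t|}$, with $C$ possibly much larger than $\mu_0$. However, a short wave riding on a current conserves its \emph{action} \cite{BG}, and the surface of a smooth solitary wave has no stagnation point. A short wave should therefore cross a solitary wave with no net amplification.

In Section \ref{Sec4} we turn this into an energy that is conserved up to lower order terms, whatever the amplitudes. We absorb the lower order terms by an artificial damping of order $-1$. The damping is then subtracted in the Duhamel formula, as one more smoothing remainder.

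\subsubsection{Gluing and the Lyapunov--Perron Argument}
For a single wave the lower order terms are compact, so $e^{L_j}$ is unitary modulo compact operators. This gives an exponential dichotomy at every nonresonant rate, with no knowledge of the eigenvalues. In Section \ref{Sec5} we glue the $N$ dichotomies by a partition of unity. The gluing error is small but loses a derivative, and the twisted Duhamel formula recovers it. The nonlinear problem is solved by a contraction in Section \ref{Sec6}.

\subsection{Further Questions}
Our classification assumes an exponential rate of convergence, however small. We do not know whether mere convergence to $\bar U$ implies such a rate for small waves. We also do not continue the incoming solutions through the collision. Computations \cite{CGHHS} indicate that collisions are slightly inelastic, and Corollary \ref{Cor} singles out the solution for which this should be proved.

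\section{Analytic Toolset}\label{Sec2}

\subsection{Paraproducts}
Let $\Delta_j$, $S_j$ be the Littlewood--Paley operators, and $T_bf=\sum_{j\geq3}S_{j-3}b\,\Delta_jf$. An operator has \emph{order} $r$ if it is bounded from $H^\sigma$ to $H^{\sigma-r}$ for every $\sigma$. We use the following standard facts for real valued functions; see \cite{Bony,Metivier,BCD}.

\begin{enumerate}[label=\textbf{(P\arabic*)}]
\item\label{P1} $T_b$ has order $0$, with norm $\lesssim\|b\|_{L^\infty}$. For an integer $\rho\geq1$, the operator $T_aT_b-T_{ab}$ has order $-\rho$, with norm $\lesssim\|a\|_{W^{\rho,\infty}}\|b\|_{W^{\rho,\infty}}$. If $g(\xi)$ is a smooth symbol of order $r$, then $[g(D),T_b]$ has order $r-1$ and $T_b^*-T_b$ has order $-1$, both with norm $\lesssim\|b\|_{W^{1,\infty}}$.
\item\label{P2} $\|(b-T_b)f\|_{H^\sigma}\lesssim\|b\|_{H^\sigma}\|f\|_{L^\infty}$ for $\sigma>0$. If $b\in\R+H^\infty$, then $b-T_b$ has order $-\infty$.
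\item\label{P3} If $g$ is smooth, $g(0)=0$ and $\sigma\geq1$, then $f\mapsto g(f)-T_{\nabla g(f)}\cdot f$ sends bounded sets of $H^\sigma$ to bounded sets of $H^{2\sigma-1}$.
\end{enumerate}

The next lemma will spare us from differentiating remainders.

\begin{lemma}\label{Interp}
Let $\Omega'\subset\Omega$ be open subsets of a Banach space, with $\Omega'$ at positive distance from the complement of $\Omega$. Let $R:\Omega\to L^2$ be smooth, with each derivative bounded, and suppose that $R(\Omega)$ is bounded in $H^\sigma$. Then for $0\le\sigma'<\sigma$, the map $R:\Omega'\to H^{\sigma'}$ is smooth, with each derivative bounded in terms of the given bounds.
\end{lemma}
\begin{proof}
We have $\|\Delta_jR\|_{L^2}\lesssim2^{-j\sigma}$ and $\|\dd^n\Delta_jR\|\lesssim_n1$ on $\Omega$. The Landau--Kolmogorov inequality on segments, followed by polarization, gives $\|\dd^l\Delta_jR\|\lesssim_n2^{-j\sigma(1-l/n)}$ on $\Omega'$ for $l<n$. Taking $n$ large, we see that $\sum_j\Delta_jR$ converges in $C^l_b(\Omega';H^{\sigma'})$.
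\end{proof}

\subsection{The Dirichlet--Neumann Operator}
A set of functions $\eta$, or of pairs $U=(\eta,v)$, is \emph{admissible in $H^s$} if it is bounded in $H^s$ and $1+\eta$ has a uniform positive lower bound on it. We quote two results from \cite[Chapter 3]{Lannes}, the first in a non-sharp form.

\begin{enumerate}[label=\textbf{(DN\arabic*)}]
\item\label{DN1} For $r\geq0$, the map $\eta\mapsto\cH[\eta]\in\mathcal L(H^r)$ is smooth on $\{\eta\in H^{r+2}:1+\eta>0\}$. The map and each of its derivatives are bounded on admissible sets.
\item\label{DN2} For sufficiently regular $U$ and $\dot U=(\dot\eta,\dot v)$, say in $H^8$,
$$
\dd G(U)\dot U=\cH[\eta]\big(\dot v-\px(B\dot\eta)\big)-\px(V\dot\eta).
$$
\end{enumerate}

By \ref{DN1}, the maps $G,B,V$ are smooth from $H^{r+2}$ to $H^r$ for $r\geq1$, and $\cN$ is smooth from $H^{r+3}$ to $H^r$. We regard the Taylor coefficient as a function of $U$ alone:
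\begin{equation}\label{Taylor}
a(U)=1+\dd B(U)\cN(U)+V\px B .
\end{equation}
Then $a-1$ is smooth from $H^{r+5}$ to $H^r$, and $a(U_j)=a_j$. A direct computation gives
\begin{equation}\label{gradq}
\nabla q(\eta_x,v,G)=(BV,-V,B).
\end{equation}

Let $U(t)$ be any smooth curve, not necessarily a solution. By \ref{DN2} and \eqref{gradq}, the equation $\pt\dot U=\dd\cN(U)\dot U$ is equivalent, for $W=(\dot\eta,\dot v-\px(B\dot\eta))$, to
\begin{equation}\label{Linearized}
\pt W_1=\cH[\eta]W_2-\px(VW_1),\qquad
\pt W_2=-\px\big(VW_2+(1+\pt B+V\px B)W_1\big).
\end{equation}

It is classical that $\cH[\eta]-\cH_0$ is smoothing for a one-dimensional surface. We need the following tame version, which is proved in Appendix \ref{App}.

\begin{lemma}\label{Smoothing}
Let $\eta\in H^\infty$ belong to an admissible set in $H^2$. For every integer $\sigma\geq0$, the operator $S[\eta]:=\cH[\eta]-\cH_0$ is compact from $L^2$ to $H^\sigma$, with norm at most $C_\sigma\|\eta\|_{H^{\sigma+2}}$. The constant depends only on $\sigma$ and the admissible set.
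\end{lemma}

We shall also use the stream function $\Theta$, defined by $(\Theta_y,-\Theta_x)=\nabla\Phi$ and $\Theta|_{y=-1}=0$. In the variable $z=(1+y)/(1+\eta)\in(0,1)$, it solves
\begin{equation}\label{Weak}
\iint\Sigma[\eta]\nabla\Theta\cdot\nabla\varphi\,\dd x\,\dd z=\int v\,\varphi|_{z=1}\,\dd x,
\qquad
\Sigma[\eta]=\begin{pmatrix}1+\eta&-z\eta_x\\-z\eta_x&\dfrac{1+z^2\eta_x^2}{1+\eta}\end{pmatrix},
\end{equation}
for all $\varphi\in H^1(\R\times(0,1))$ vanishing at $z=0$. By Poincar\'e's inequality, this problem is uniformly coercive on admissible sets in $H^2$. With $\cK[\eta]v:=\Theta|_{z=1}$, we have
$$
\cH[\eta]=-\px\cK[\eta],\qquad \cK_0:=\cK[0]=D^{-1}\tanh D .
$$

\begin{lemma}\label{Local}
Let $\eta,\tilde\eta$ belong to an admissible set in $H^2$, and let $\chi(x)$ be smooth with $|\chi|\leq1$. Then
$$
\|\cH[\eta]\chi-\chi\cH[\tilde\eta]\|_{L^2\to H^{-1/2}}\lesssim
\delta:=\|\chi_x\|_{L^\infty}+\|\chi(\eta-\tilde\eta)\|_{L^\infty}+\|\chi(\eta_x-\tilde\eta_x)\|_{L^\infty}.
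$$
\end{lemma}
\begin{proof}
Let $\Theta$ solve \eqref{Weak} for $(\tilde\eta,v)$. Up to errors $O(\delta\|v\|_{L^2}\|\varphi\|_{H^1})$,
$$
\iint\Sigma[\eta]\nabla(\chi\Theta)\cdot\nabla\varphi\quad\text{equals}\quad
\iint\Sigma[\tilde\eta]\nabla\Theta\cdot\nabla(\chi\varphi)=\int\chi v\,\varphi|_{z=1}.
$$
Coercivity and the trace theorem give $\|\cK[\eta]\chi-\chi\cK[\tilde\eta]\|_{L^2\to H^{1/2}}\lesssim\delta$. It remains to write $\cH[\eta]\chi-\chi\cH[\tilde\eta]=-\px(\cK[\eta]\chi-\chi\cK[\tilde\eta])-\chi_x\cK[\tilde\eta]$.
\end{proof}

\section{Paralinearization near the Superposition}\label{Sec3}

\subsection{Paralinearization of the Dirichlet--Neumann Operator}
The following formula is due to Alazard--M\'etivier \cite{AM}; see also \cite{ABZ}. We include a short proof, since our $\psi$ does not decay and we need no sharp index.

\begin{proposition}\label{PL_DN}
For an integer $s\geq8$, the remainder
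$$
R_0(U)=G(U)-\cH_0(v-\px T_B\eta)+\px T_V\eta
$$
is bounded in $H^{2s-7}$ on admissible sets in $H^s$.
\end{proposition}
\begin{proof}
Since $R_0$ is bounded in $L^2$, it suffices to estimate $\Delta_jR_0$ for large $\lambda=2^j$. Fix $\theta<1$ with $2\theta(s-3)>2s-7$. Split $U=U^\flat+U^\sharp$, where $U^\flat$ is a smooth truncation to frequencies $|\xi|\lesssim\lambda^\theta$. Then
$$
\|U^\sharp\|_{H^3}\lesssim\lambda^{-\theta(s-3)},\qquad \|U^\flat\|_{H^\sigma}\lesssim_\sigma\lambda^{\theta\sigma}\quad(\sigma\geq0).
$$
In particular the segment $[U^\flat,U]$ is admissible for large $\lambda$.

We expand $G$ to first order at $U^\flat$, using \ref{DN1} and \ref{DN2}. We then replace $B(U^\flat),V(U^\flat)$ by $B=B(U)$, $V=V(U)$, from which they differ by $O(\|U^\sharp\|_{H^3})$ in $H^1$. This yields
$$
G(U)=\cH[\eta^\flat]\big(v-\px(B\eta^\sharp)\big)-\px(V\eta^\sharp)+O_{L^2}\big(\lambda^{-2\theta(s-3)}\big).
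$$
The functions $T_B\eta^\flat$ and $T_V\eta^\flat$ have frequencies $\lesssim\lambda^\theta$, so $\Delta_j$ annihilates them. Hence
$$
\Delta_jR_0=\Delta_jS[\eta^\flat]\big(v-\px(B\eta^\sharp)\big)
-\Delta_j\px\big(\cH_0(B-T_B)\eta^\sharp+(V-T_V)\eta^\sharp\big)+O_{L^2}\big(\lambda^{-2\theta(s-3)}\big).
$$
By Lemma \ref{Smoothing}, the first term is $O(\lambda^{-\sigma+\theta(\sigma+2)})$ for every $\sigma$, so it decays faster than any power of $\lambda$. By \ref{P2} and $B,V\in H^{s-2}$, the second term is $O(\lambda^{-(s-3)}\lambda^{-\theta(s-3)})$. Therefore $\|\Delta_jR_0\|_{L^2}\lesssim\lambda^{-2\theta(s-3)}$.
\end{proof}

\subsection{The Interaction Error}
Set
$$
\bar V=\sum_jV_j,\qquad \bar a=1+\sum_j(a_j-1),\qquad \bar B=B(\bar U).
$$
From now on $t\geq T_1$, where $T_1\geq1$ is so large that $1+\bar\eta$ has a positive lower bound. We call a function of $(t,x)$ \emph{negligible} if it is $O(e^{-\mu t})$ in every $H^\sigma$, together with all its time derivatives, for every $\mu<\mu_0$.

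\begin{lemma}\label{Error}
The functions $\mathbf e:=\cN(\bar U)-\pt\bar U$, $V(\bar U)-\bar V$ and $a(\bar U)-\bar a$ are negligible.
\end{lemma}
\begin{proof}
For $i\neq j$, we have $\|e^{-\kappa|x-\xi_i|}e^{-\kappa|x-\xi_j|}\|_{L^2}\lesssim te^{-\mu_0t}$. Let $\Theta_j$ be the flattened stream function of $U_j$. Then $\sum_j\Theta_j$ satisfies \eqref{Weak} for $\bar U$, up to the error
$$
\sum_j\iint\big(\Sigma[\bar\eta]-\Sigma[\eta_j]\big)\nabla\Theta_j\cdot\nabla\varphi=O\big(te^{-\mu_0t}\|\varphi\|_{H^1}\big).
$$
Thus $G(\bar U)-\sum_jG(U_j)$ is $O(te^{-\mu_0t})$ in $H^{-1/2}$. By \ref{DN1}, all its time derivatives are bounded in every $H^\sigma$. Interpolation in $x$ and in $t$ shows that it is negligible.

If $g$ is smooth with $g(0)=0$, then $g(\sum_jf_j)-\sum_jg(f_j)=O(\sum_{i\neq j}|f_i||f_j|)$ for bounded $f_j$. We apply this to $B,V,q$, which are smooth functions of $(\eta_x,v,G)$, and interpolate again. It follows that $\bar B-\sum_jB_j$, $V(\bar U)-\bar V$ and $\mathbf e$ are negligible. The last assertion follows from
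$$
a(\bar U)=1+\pt\bar B+V(\bar U)\px\bar B+\dd B(\bar U)\mathbf e .\qedhere
$$
\end{proof}

\subsection{The Good Unknown and the Reduced System}
We use the spaces
$$
Y^s=H^s\times H^{s-1},\qquad X^s=H^s\times H^{s-1/2},\qquad
\|W\|_s:=\big\|(W_1,\cK_0^{1/2}W_2)\big\|_{H^s}\simeq\|W\|_{X^s}.
$$
Note that $Y^{s+1}\subset H^s\subset X^s\subset Y^s$. For $U=\bar U+u$, define the good unknown
\begin{equation}\label{GU}
W=\Psi_t(u):=\Big(u_1,\ u_2-\px\big(\bar Bu_1+T_{B(\bar U+u)-\bar B}\,u_1\big)\Big).
\end{equation}
The map $\Psi_t$ is smooth near $0$ in $Y^4$, with bounds uniform in $t$. Its differential $\dd\Psi_t(0)$ is triangular, with uniformly bounded inverse. Hence $\Psi_t$ has an inverse, smooth in $(t,W)$, on a ball $\|W\|_{Y^4}<2\delta_1$ independent of $t$.

We say that a map of $(t,W)$ is \emph{regular from $X^s$ to $Z$} if it is smooth in $W$ on the set $\{W\in X^s:\|W\|_{Y^4}<\delta_1\}$ with values in $Z$, and if the map and each of its $W$-derivatives are continuous in $(t,W)$ and bounded on bounded subsets, uniformly in $t$. The identity
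$$
u=\big(W_1,\ W_2+\px(\bar BW_1+T_{B(\bar U+u)-\bar B}W_1)\big)
$$
and \ref{P1} show that $\Psi_t^{-1}$ and its time derivatives are regular from $X^s$ to $Y^s$, for every $s\geq4$. For $p=(p_1,p_2)$, we introduce the operators
\begin{equation}\label{AGamma}
A(t)W=\begin{pmatrix}\cH[\bar\eta]W_2-\px(\bar VW_1)\\-\px(\bar VW_2+\bar aW_1)\end{pmatrix},
\qquad
\Gamma_pW=-\px\begin{pmatrix}T_{p_1}W_1\\T_{p_1}W_2+T_{p_2}W_1\end{pmatrix}.
\end{equation}
Both are bounded from $X^{k+1}$ to $X^k$ for $k\ge0$, the second with norm $\lesssim\|p\|_{L^\infty}$.

\begin{proposition}\label{Reduced}
Under the change of unknown \eqref{GU}, the system \eqref{EQ} is equivalent to
\begin{equation}\label{EQ_Red}
\pt W=A(t)W+\Gamma_{p(t,W)}W+R(t,W),\qquad p(t,W)=\big(V(U)-\bar V,\ a(U)-\bar a\big),
\end{equation}
where $p$ and $R$ have the following properties:
\begin{enumerate}[label=\textbf{(R\arabic*)}]
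\item\label{R1} $p$ and $\pt p$ are regular from $X^{11}$ to $H^2$, and $p(t,0)$ is negligible.
\item\label{R2} For each integer $s\geq12$, the map $R$ is regular from $X^s$ to $X^{s+2}$.
\item\label{R3} $R(t,0)$ is negligible, and $\|\dd_WR(t,0)\|_{X^{12}\to X^{14}}\to0$ as $t\to\infty$.
\end{enumerate}
\end{proposition}
\begin{proof}
By the chain rule in $Y^4$, the system is equivalent to $\pt W=\cM(t,W)$, where
\begin{equation}\label{Push}
\cM(t,\Psi_t(u))=(\pt\Psi_t)(u)+\dd\Psi_t(u)\big(\cN(\bar U+u)-\pt\bar U\big).
\end{equation}
We define $R=\cM-AW-\Gamma_pW$. Property \ref{R1} follows from \eqref{Taylor}, \ref{DN1} and Lemma \ref{Error}. Also, $R$ is smooth with values in $L^2$, with all derivatives bounded on the sets considered below.

\smallskip\noindent\textbf{Step 1: Gain of Regularity.}
Let $W$ range in a bounded subset of $X^s$ with $\|W\|_{Y^4}<2\delta_1$. Then $U$ is admissible in $H^{s-1}$, and $G,B,V$ are bounded in $H^{s-3}\subset W^{s-4,\infty}$. Write $f\equiv g$ if $f-g$ is bounded in $H^{2s-9}$, uniformly in $t$ and $W$.

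Any paraproduct acting on the smooth background is $\equiv0$. By \ref{P2}, multiplication by $\bar B$, $\bar V$ or $\bar a-1$ may be replaced by the corresponding paraproduct. Together with Lemma \ref{Smoothing}, this gives $W_2\equiv u_2-\px T_Bu_1$ and
\begin{equation}\label{Target}
(A+\Gamma_p)W\equiv\big(\cH_0W_2-\px T_VW_1,\ -\px(T_VW_2+W_1+T_{a-1}W_1)\big).
\end{equation}
Proposition \ref{PL_DN}, with $s-1$ in place of $s$, shows that $\cM_1=G-\pt\bar\eta$ is $\equiv$ the first component of \eqref{Target}.

For the second component, write $B^\circ=\dd B(U)\cN(U)$. From \eqref{Push}, and from \ref{P3} with \eqref{gradq},
$$
\cM_2\equiv\cN_2(U)-\px T_{B^\circ}u_1-\px T_BG,\qquad
\cN_2(U)\equiv\px\big(-u_1+T_{BV}\px u_1-T_Vu_2+T_BG\big).
$$
The terms containing $G$ cancel. By \eqref{GU}, $u_2$ equals $W_2+T_B\px u_1+T_{\px B}u_1$ up to a function bounded in every $H^\sigma$. By \ref{P1}, the functions $(T_VT_B-T_{VB})\px u_1$ and $(T_VT_{\px B}-T_{V\px B})u_1$ are bounded in $H^{2s-5}$. Therefore
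$$
\cM_2\equiv-\px\big(T_VW_2+W_1+T_{B^\circ+V\px B}W_1\big),
$$
which is the second component of \eqref{Target}. Thus $R\equiv0$. Since $2s-9\geq s+3$, Lemma \ref{Interp} shows that $R$ is regular from $X^s$ to $H^{s+5/2}$. This proves \ref{R2}.

\smallskip\noindent\textbf{Step 2: Behavior at $W=0$.}
The function $R(t,0)=\dd\Psi_t(0)\mathbf e$ is negligible. Differentiating \eqref{Push} at $u=0$ gives
$$
\dd_W\cM(t,0)\,\dd\Psi_t(0)=\pt\dd\Psi_t(0)+\dd\Psi_t(0)\,\dd\cN(\bar U)+\dd^2\Psi_t(0)(\mathbf e,\cdot).
$$
The sum of the first two terms on the right is the operator in \eqref{Linearized}, taken along $\bar U$, composed with $\dd\Psi_t(0)$. By Lemma \ref{Error}, the coefficients of that operator differ negligibly from those of $A(t)$. Hence
$$
\dd_WR(t,0)=\dd_W\cM(t,0)-A(t)-\Gamma_{p(t,0)}\longrightarrow0\quad\text{in }\mathcal L(X^{12},L^2).
$$
This operator is bounded in $\mathcal L(X^{12},H^{29/2})$ by Step 1, so \ref{R3} follows by interpolation.
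\end{proof}

\section{Wave Action and the Paradifferential Propagator}\label{Sec4}

In this section, $p=p(t,x)$ is a given coefficient in the space $\fP=C_b^1([T,\infty);H^2)$, where $T\geq T_1$. We write
$$
|p|=|p|(t)=\|p(t)\|_{H^2}+\|\pt p(t)\|_{H^2},\qquad\|p\|_{\fP}=\sup_{t\geq T}|p|(t),\qquad
\cP_p=\pt-A(t)-\Gamma_p .
$$
Everything below also applies to a single wave, that is, to $N=1$.

\subsection{Two Sign Conditions}
The following facts are well known. Apart from smoothness and decay, they are the only information on the waves that we need.

\begin{lemma}\label{Signs}
For a smooth solitary wave, $1-V/c$ and $a=1+(V-c)\px B$ have positive lower bounds.
\end{lemma}
\begin{proof}
Both functions tend to $1$ at infinity, so it suffices to prove that they are positive. The kinematic condition gives $\Theta=c\eta$ on the surface. The harmonic function $\Theta/c-y$ thus vanishes on the surface, equals $1$ on the bottom, and has nonnegative lower limit at infinity. It is therefore positive in the fluid, and Hopf's lemma gives $V/c-1<0$.

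The pressure $P=c\Phi_x-|\nabla\Phi|^2/2-y$ is superharmonic. It vanishes on the surface, satisfies $P_y=-1$ on the bottom, and has nonnegative lower limit at infinity. Hence it is positive in the fluid, and $-P_y>0$ on the surface. Using $B=(V-c)\eta_x$, one checks that $-P_y=a$ there.
\end{proof}

After enlarging $T_1$, the functions $\bar a$ and
$$
J:=\prod_{j=1}^N(1-V_j/c_j)
$$
have positive lower bounds. Let $D_t=\pt+\bar V\px$. Since $\pt V_j=-c_j\px V_j$, we have
\begin{equation}\label{Jacobian}
D_t\log J-\px\bar V=\sum_{i\neq j}\frac{V_i\,\px V_j}{V_j-c_j}.
\end{equation}
The right-hand side is exponentially small, and it vanishes if $N=1$. In other words, $J$ is a bounded approximate Jacobian for the flow of $\bar V$.

\subsection{The Adapted Energy}
We use the same symbol for a quadratic form and for its symmetric bilinear form.

\begin{proposition}\label{Energy}
There is $\delta_0>0$ with the following property. If $\|p\|_{\fP}\leq\delta_0$, then for every integer $k\geq2$ there is a time dependent quadratic form $\En_k$ on $X^k$ such that, with constants independent of $t$ and $p$:
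\begin{enumerate}[label=\textbf{(E\arabic*)}]
\item\label{E1} $\En_k(W)\simeq\|W\|_k^2$ and $\En_k(W,\jD^{-1}W)\gtrsim\|W\|_{k-1/2}^2$.
\item\label{E2} For $W\in X^{k+1}$, the form $\dot\En_k(W):=(\pt\En_k)(W)+2\En_k\big(W,(A+\Gamma_p)W\big)$ satisfies
$$
|\dot\En_k(W)|\lesssim\big(|p|+t^{-1}\big)\|W\|_k^2+\|W\|_k\|W\|_{k-1/2}.
$$
\item\label{E3} If $N=1$ and $p=0$, then $\En_k$ is independent of time in the frame of the wave, and $\dot\En_k$ is the form of a compact operator on $X^k$.
\end{enumerate}
\end{proposition}
\begin{proof}
\textbf{Step 1: Definition and Coercivity.}
Let $\Lambda=\px\cK_0^{1/2}$. It has a smooth symbol of order $1/2$, and $\Lambda^*\Lambda=\cH_0\px$. Set
$$
\zeta=\px^kW_1,\qquad\omega=\px^{k-1}W_2,\qquad\nu=\Lambda\omega,\qquad
\bV=\bar V+T_{p_1},\qquad\ba=\bar a+T_{p_2}.
$$
Then $\|W\|_k\simeq\|\zeta\|_{L^2}+\|\nu\|_{L^2}+\|W\|_0$, while $\|\omega\|_{L^2}+\|\zeta\|_{H^{-1/2}}\lesssim\|W\|_{k-1/2}$. With $\langle\cdot,\cdot\rangle$ the inner product of $L^2$, define
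\begin{equation}\label{Def_E}
\begin{gathered}
m=J^{2k+1/2}\,\bar a^{-1/2},\qquad n=2k\bar V_xm-D_tm,\\
\En_k(W)=\langle m\zeta,\ba\zeta\rangle+\langle m\nu,\nu\rangle+\langle n\zeta,\omega\rangle+C_0\|W\|_0^2 .
\end{gathered}
\end{equation}

Choose $\delta_0$, independent of $k$, so that $\|T_{p_2}\|_{L^2\to L^2}\leq\frac12\inf\bar a$. Commuting $m^{1/2}$ with $\ba$, we find
$$
\En_k(W)\geq c\big(\|\zeta\|_{L^2}^2+\|\nu\|_{L^2}^2\big)-C\|W\|_k\|W\|_{k-1/2}+C_0\|W\|_0^2 .
$$
Next let $Z=\jD^{-1/2}W$. Commuting $\jD^{1/2}$ with the coefficients, we find
$$
\En_k(W,\jD^{-1}W)\geq\En_k(Z)-C\|Z\|_k\|Z\|_{k-1/2}.
$$
In both inequalities, $c$ and $C$ are independent of $C_0$. Since $\|W\|_{k-1/2}\leq\epsilon\|W\|_k+C_\epsilon\|W\|_0$, property \ref{E1} holds once $C_0$ is large.

\smallskip\noindent\textbf{Step 2: Differentiated Equations.}
The form $\dot\En_k$ is the time derivative of $\En_k(W)$, computed with $\pt W=(A+\Gamma_p)W$. Let us call an operator $K$ \emph{lower order} if it is uniformly bounded from $X^{k-1/2}$ to $L^2$ and, at each time, compact from $X^k$ to $L^2$.

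Every lower order operator below either contains $S[\bar\eta]$, or is pseudodifferential with a symbol that decays rapidly in $x$. The decay comes from a factor $\bar V$, $\bar a-1$, $m-1$ or $n$, or a derivative of one of these. Compactness thus follows from Lemma \ref{Smoothing} or from Rellich's theorem.

The Leibniz rule and \ref{P1} give
\begin{equation}\label{Diff_Eq}
\begin{aligned}
\pt\zeta&=-\bV\zeta_x-(k+1)\bar V_x\zeta+\Lambda^*\nu+r_1,\\
\pt\omega&=-\bV\omega_x-k\bar V_x\omega-\ba\zeta+r_2,\\
\pt\nu&=-\bV\nu_x-(k+\tfrac12)\bar V_x\nu-\Lambda\ba\zeta+r_3 .
\end{aligned}
\end{equation}
Here each of $r_1$, $\jD^{1/2}r_2$, $r_3$ has the form $KW+O_{L^2}(|p|\,\|W\|_k)$, with $K$ lower order. The third line follows by applying $\Lambda$ to the second, because $[\Lambda,\bar V]\px-\frac12\bar V_x\Lambda$ has order $-1/2$.

\smallskip\noindent\textbf{Step 3: Cancellation.}
Write $\sim$ for equality of forms up to $O(|p|\,\|W\|_k^2)$ and finitely many terms $\langle K'W,KW\rangle$, where $K':X^k\to L^2$ is bounded and $K$ is lower order.

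By \ref{P1} and \ref{P2}, the operator $\ba^*m-m\ba$ has order $-1$ and norm $O(|p|)$. Likewise, the $p$-dependent parts of $m\ba\bV\px$, $m\bV\px$ and $n\bV\px$ are skew-adjoint, up to operators of order $0$ and norm $O(|p|)$. Integrating by parts in \eqref{Diff_Eq}, we therefore obtain
\begin{align*}
\frac{\dd}{\dd t}\langle m\zeta,\ba\zeta\rangle&\sim\int\big(D_t(m\bar a)-(2k+1)\bar V_xm\bar a\big)\zeta^2\,\dd x+2\langle\Lambda m\ba\zeta,\nu\rangle,\\
\frac{\dd}{\dd t}\langle m\nu,\nu\rangle&\sim\int\big(D_tm-2k\bar V_xm\big)\nu^2\,\dd x-2\langle m\Lambda\ba\zeta,\nu\rangle,\\
\frac{\dd}{\dd t}\langle n\zeta,\omega\rangle&\sim\int n(\nu^2-\bar a\zeta^2)\,\dd x .
\end{align*}
In the last line we discarded $\int(D_tn-2k\bar V_xn)\zeta\omega\,\dd x$ and $\langle\nu,[\Lambda,n]\omega\rangle$, which are $\sim0$. The flat operator $W\mapsto(\cH_0W_2,-\px W_1)$ is skew-adjoint for $\|\cdot\|_0$, so $\frac{\dd}{\dd t}\|W\|_0^2\sim0$.

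We now add these relations. The mixed terms give $2\langle[\Lambda,m]\ba\zeta,\nu\rangle\sim0$. The coefficient of $\nu^2$ vanishes by the choice of $n$. By the choice of $m$, the coefficient of $\zeta^2$ is
$$
m\bar a\big(2D_t\log m+D_t\log\bar a-(4k+1)\bar V_x\big)=(4k+1)\,m\bar a\,\big(D_t\log J-\bar V_x\big).
$$
By \eqref{Jacobian}, this is $O(t^{-1})$, and it is zero when $N=1$. This proves \ref{E2} and \ref{E3}.
\end{proof}

\subsection{The Propagator and the Twisted Duhamel Formula}
Fix $\mu>0$. Let $\fE^k$ be the space of $W\in C([T,\infty);X^k)$ with
$$
\|W\|_{\fE^k}=\sup_{t\geq T}e^{\mu(t-T)}\|W(t)\|_k<\infty .
$$

\begin{theorem}\label{Propagator}
Let $\|p\|_{\fP}\leq\delta_0$ and $\beta\geq0$, and let $k\geq3$ be an integer.
\begin{enumerate}[label=\textbf{(F\arabic*)}]
\item\label{F1} The operator $\cP_p-\beta\jD^{-1}$ has a strongly continuous propagator $\bF(p;t,\tau)$ on $X^k$, defined for $t,\tau\geq T$. For a source in $C_tX^k$ and a datum in $X^k$, Duhamel's formula gives the unique solution in $C_tX^k$.
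\item\label{F2} There are $\beta_k,\epsilon_k>0$ such that, if $\beta\geq\beta_k$ and $\|p\|_{\fP}+T^{-1}\leq\epsilon_k$, then
$$
\|\bF(p;t,\tau)\|_{\mathcal L(X^k)}\leq C_ke^{\mu(\tau-t)/2},\qquad T\leq t\leq\tau .
$$
\item\label{F3} Under the same conditions, the operator
$$
(\cF_pf)(t)=-\int_t^\infty\bF(p;t,\tau)f(\tau)\,\dd\tau
$$
is bounded on $\fE^k$, uniformly in $T$ and $p$. For $W,f\in\fE^k$, the equation $\cP_pW=f$ is equivalent to the twisted Duhamel formula
\begin{equation}\label{Duhamel}
W=\cF_p\big(f-\beta\jD^{-1}W\big).
\end{equation}
\end{enumerate}
\end{theorem}
\begin{proof}
Proposition \ref{Energy} and Gr\"onwall's lemma give a priori estimates in every $X^l$, $l\geq2$, in both time directions. The estimate in $X^{k-1}$ gives uniqueness. For existence, take smooth data and add a viscosity $\pm\epsilon\px^2$, with the sign given by the time direction. We have
$$
\En_l(W,\px^2W)=-\En_l(\px W)+O(\|W\|_l\|\px W\|_l)\leq C\|W\|_l^2,
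$$
so the estimates are uniform in $\epsilon$ and we may let $\epsilon\to0$. General data are reached by density. This proves \ref{F1}.

If $W$ is a smooth solution of $\pt W=(A+\Gamma_p+\beta\jD^{-1})W$, then \ref{E1} and \ref{E2} give
$$
\frac{\dd}{\dd t}\En_k(W)\geq-C\epsilon_k\|W\|_k^2-C\|W\|_k\|W\|_{k-1/2}+c\beta\|W\|_{k-1/2}^2\geq-\mu\En_k(W),
$$
provided that $\epsilon_k$ is small and $\beta$ is large. This proves \ref{F2}, and the boundedness of $\cF_p$ follows.

Finally, $\cP_pW=f$ means $(\cP_p-\beta\jD^{-1})W=f-\beta\jD^{-1}W$. Apply Duhamel's formula between $t$ and $\tau$. Since $\bF(p;t,\tau)W(\tau)\to0$ as $\tau\to\infty$, we obtain \eqref{Duhamel}. The converse follows by differentiation.
\end{proof}

\section{Exponential Dichotomies}\label{Sec5}

\subsection{A Single Solitary Wave}
Apply \ref{F1} with $N=1$, $p=0$, $\beta=0$, and pass to the moving frame. This shows that $L_j$ generates a strongly continuous group on $X^k$ for every integer $k\geq3$.

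\begin{proposition}\label{Dichotomy}
For $\mu>0$, let $E_j^\mu\subset H^\infty$ be the real subspace corresponding to the generalized eigenfunctions of $L_j$ with eigenvalues of real part $<-\mu$. It is finite dimensional. If $\mu$ is nonresonant, there is a projection $\Pi_j$ onto $E_j^\mu$, which commutes with the group and is bounded on every $X^k$, $k\geq3$. Moreover, for some $\gamma=\gamma_k>0$,
$$
\|e^{tL_j}\Pi_j\|_{\mathcal L(X^k)}\lesssim e^{-(\mu+\gamma)t},\qquad
\|e^{-tL_j}(1-\Pi_j)\|_{\mathcal L(X^k)}\lesssim e^{(\mu-\gamma)t},\qquad t\geq0 .
$$
\end{proposition}
\begin{proof}
Equip the complexification of $X^k$ with the inner product given by $\En_k$. By \ref{E3}, there is a compact operator $K$ such that
$$
(e^{L_j})^*e^{L_j}-1=\int_0^1(e^{tL_j})^*Ke^{tL_j}\,\dd t .
$$
The integrand is compact and continuous in norm, so the integral is compact. As $e^{L_j}$ is invertible, it is unitary modulo compact operators. Hence $z-e^{L_j}$ is Fredholm for $|z|\neq1$. It is invertible for $z=0$ and for large $z$. By the analytic Fredholm theorem, the spectrum of $e^{L_j}$ off the unit circle consists of isolated eigenvalues of finite algebraic multiplicity.

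Take a small circle around such an eigenvalue, avoiding the spectra on both $X^k$ and $X^{k+1}$. The Riesz projection on $X^{k+1}$ is the restriction of the one on $X^k$. Since $X^{k+1}$ is dense and the ranks are finite, the two ranges coincide. Thus these spectral subspaces do not depend on $k$, and they lie in $H^\infty$.

Each of these subspaces is finite dimensional and invariant under the group, so it is spanned by generalized eigenfunctions of $L_j$. Conversely, a generalized eigenfunction of $L_j$ for $\lambda$ is one of $e^{L_j}$ for $e^\lambda$. Hence $E_j^\mu$ corresponds to the finitely many spectral points of $e^{L_j}$ in $|z|<e^{-\mu}$. If $\mu$ is nonresonant, there is no spectrum on $|z|=e^{-\mu}$. We let $\Pi_j$ be the Riesz projection of this circle, and the bounds follow from the spectral radius formula.
\end{proof}

From now on $\mu$ is nonresonant. Let $(\mathsf t_jW)(t,x)=W(t,x+\xi_j(t))$, and set
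$$
\cP^j=\mathsf t_j^{-1}(\pt-L_j)\mathsf t_j,\qquad \pi_jW=\Pi_j(\mathsf t_jW)(T).
$$
Thus $\cP^j=\pt-A_j(t)$, where $A_j$ is given by \eqref{AGamma} with $\eta_j,V_j,a_j$ in place of $\bar\eta,\bar V,\bar a$. Let $k\geq4$, $f\in\fE^k$ and $b_j\in E_j^\mu$. By Proposition \ref{Dichotomy}, the problem $\cP^jW=f$, $\pi_jW=b_j$ has exactly one solution $W=\cI_j(f,b_j)$ in $\fE^k$, namely
\begin{equation}\label{LP}
\begin{aligned}
(\mathsf t_jW)(t)=e^{(t-T)L_j}b_j&+\int_T^te^{(t-\tau)L_j}\Pi_j(\mathsf t_jf)(\tau)\,\dd\tau\\
&-\int_t^\infty e^{(t-\tau)L_j}(1-\Pi_j)(\mathsf t_jf)(\tau)\,\dd\tau .
\end{aligned}
\end{equation}
The norm of $\cI_j:\fE^k\times E_j^\mu\to\fE^k$ is bounded independently of $T$.

\subsection{Gluing}
Set $E^\mu=\prod_jE_j^\mu\cong\R^{d(\mu)}$ and $\pi=(\pi_1,\dots,\pi_N)$.

\begin{proposition}\label{Gluing}
Let $k\geq5$ be an integer, and let $\|p\|_{\fP}+T^{-1}$ be sufficiently small, depending on $k$. For all $f\in\fE^k$ and $b\in E^\mu$, the problem
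$$
\cP_pW=f,\qquad\pi W=b
$$
has a unique solution $W=\cI(p)(f,b)$ in $\fE^k$. It satisfies $\|W\|_{\fE^k}\leq C_k(\|f\|_{\fE^k}+|b|)$, with $C_k$ independent of $T$ and $p$.
\end{proposition}
\begin{proof}
Fix $\beta=\beta_k$. In this proof, $o(1)$ denotes a quantity that tends to zero with $\|p\|_{\fP}+T^{-1}$.

\smallskip\noindent\textbf{Step 1: Localization.}
Take a smooth partition of unity $\phi_1,\dots,\phi_N$ on $\R$, with $\phi_j=1$ near $c_j$ and $\phi_j'$ compactly supported. Set $\chi_j(t,x)=\phi_j(x/t)$. We claim that for each integer $l\geq3$,
\begin{align}
\|(\cP_p\chi_j-\chi_j\cP^j)W\|_{\fE^l}+\|(\cP^j\chi_j-\chi_j\cP_p)W\|_{\fE^l}&\leq o(1)\|W\|_{\fE^{l+1}},\label{Loc1}\\
|\pi_i(\chi_jW)-\delta_{ij}\pi_iW|&\leq o(1)\|W\|_{\fE^l}.\label{Loc2}
\end{align}

All derivatives of $\chi_j$ are $O(t^{-1})$, and the waves other than the $j$-th are exponentially small on its support. This handles the local terms in \eqref{Loc1}, while $\Gamma_p$ contributes $O(\|p\|_{\fP})$. The nonlocal terms are $\cH[\bar\eta]\chi_j-\chi_j\cH[\eta_j]$ and $\cH[\eta_j]\chi_j-\chi_j\cH[\bar\eta]$. They are bounded on $H^{l+1/2}$ by \ref{DN1}, and are $O(t^{-1})$ from $L^2$ to $H^{-1/2}$ by Lemma \ref{Local}. By interpolation they are $o(1)$ from $H^{l+1/2}$ to $H^l$. This proves \eqref{Loc1}.

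As $T\to\infty$, multiplication by $\chi_j(T,\cdot+\xi_i(T))$ converges strongly to $\delta_{ij}$ on the dual space $H^{-l}\times H^{1/2-l}$. Since $\Pi_i$ has finite rank, \eqref{Loc2} follows.

\smallskip\noindent\textbf{Step 2: A Priori Estimate.}
Let $W\in\fE^k$ be a solution. We apply \eqref{LP} to $\chi_jW$ in $\fE^{k-1}$, and sum over $j$. By Step 1,
$$
\|W\|_{\fE^{k-1}}\lesssim\|f\|_{\fE^k}+|b|+o(1)\|W\|_{\fE^k}.
$$
The lost derivative is recovered by \eqref{Duhamel}, which gives
$$
\|W\|_{\fE^k}\lesssim\|f\|_{\fE^k}+\|W\|_{\fE^{k-1}}.
$$
These two inequalities imply the stated bound, and hence uniqueness.

\smallskip\noindent\textbf{Step 3: Existence.}
Let $\cJ(f,b)=\sum_j\chi_j\cI_j(f,b_j)$. By Step 1,
\begin{equation}\label{Approx}
\big\|(\cP_p,\pi)\cJ(f,b)-(f,b)\big\|_{\fE^k\times E^\mu}\leq o(1)\big(\|f\|_{\fE^{k+1}}+|b|\big).
\end{equation}
This approximate inverse loses a derivative, so we apply it only to the smoothing error of the propagator. Define
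$$
\cJ'(f,b)=\cF_pf+\cJ\big(-\beta\jD^{-1}\cF_pf,\ b-\pi\cF_pf\big).
$$
We have $\cP_p\cF_pf=f+\beta\jD^{-1}\cF_pf$, and $\jD^{-1}\cF_p$ is bounded from $\fE^k$ to $\fE^{k+1}$. Hence \eqref{Approx} shows that $(\cP_p,\pi)\cJ'=1+o(1)$ as an operator on $\fE^k\times E^\mu$. A Neumann series now gives a solution.
\end{proof}

\section{The Manifold of Multi-Solitons}\label{Sec6}

Fix a nonresonant $\mu\in(0,\mu_0)$. We work in the Banach space
$$
\fW=\{W\in\fE^{12}:\pt W\in\fE^{11}\},\qquad\|W\|_{\fW}=\|W\|_{\fE^{12}}+\|\pt W\|_{\fE^{11}} .
$$

\subsection{The Solution Map}

\begin{proposition}\label{Fixed}
There exist $T_0,\rho,\varepsilon>0$ with the following property. For $T\geq T_0$ and $b\in E^\mu$ with $|b|<\varepsilon$, the equation \eqref{EQ_Red} has exactly one solution $W_{T,b}$ on $[T,\infty)$ such that $\|W\|_{\fW}\leq\rho$ and $\pi W=b$. The map $b\mapsto W_{T,b}\in\fW$ is $C^1$, and $W_{T,b}\in\fE^k$ for every $k$.
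\end{proposition}
\begin{proof}
Here constants are independent of $T$, and $o(1)$ refers to $T\to\infty$.

\smallskip\noindent\textbf{Part 1: The Fixed Point Equation.}
For small $W\in\fW$, set $p[W](t)=p(t,W(t))$ and $R[W](t)=R(t,W(t))$. By \ref{R1}--\ref{R3} and Taylor's formula, these are $C^1$ maps from a ball of $\fW$ to $\fP$ and to $\fE^{14}$ respectively. They satisfy
\begin{equation}\label{Small}
\|p[W]\|_{\fP}+\|R[W]\|_{\fE^{14}}+\|\dd R[W]\|_{\fW\to\fE^{14}}\leq C\|W\|_{\fW}+o(1),\qquad
\|\dd p[W]\|_{\fW\to\fP}\leq C .
\end{equation}
The assumption $\mu<\mu_0$ is used here, to obtain $\|R[0]\|_{\fE^{14}}\lesssim e^{-\mu T}$.

If $\rho$ is small and $T$ is large, Proposition \ref{Gluing} applies to $p[W]$ for $k=12,13,14$, whenever $\|W\|_{\fW}\leq\rho$. Such a $W$ solves \eqref{EQ_Red} with $\pi W=b$ if and only if
\begin{equation}\label{FP}
W=\mathscr T(W,b):=\cI(p[W])\big(R[W],b\big).
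\end{equation}

\smallskip\noindent\textbf{Part 2: Contraction.}
By uniqueness in Proposition \ref{Gluing},
$$
\big(\cI(p)-\cI(p')\big)(f,b)=\cI(p)\big(\Gamma_{p-p'}\cI(p')(f,b),\,0\big).
$$
Each variation of $p$ thus costs one derivative. Applying this identity twice shows that $p\mapsto\cI(p)$ is $C^1$, with bounded derivative, with values in $\mathcal L(\fE^{14}\times E^\mu,\fE^{12})$. Since $\pt\cI(p)(f,b)=(A+\Gamma_p)\cI(p)(f,b)+f$, the same holds with target $\fW$.

The two lost derivatives are exactly the two gained by $R$. Therefore $\mathscr T$ is $C^1$, and \eqref{Small} gives
$$
\|\mathscr T(0,b)\|_{\fW}\leq C|b|+o(1),\qquad
\|\dd_W\mathscr T(W,b)\|_{\mathcal L(\fW)}\leq C(\rho+|b|)+o(1).
$$
Choose $\rho$ small, then $\varepsilon\ll\rho$, then $T_0$ large, so that these bounds are at most $\rho/4$ and $1/2$ respectively. Then $\mathscr T(\cdot,b)$ is a contraction of the closed ball of radius $\rho$ into its interior. Its fixed point $W_{T,b}$ is $C^1$ in $b$ by the implicit function theorem.

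\smallskip\noindent\textbf{Part 3: Higher Regularity.}
Suppose that $W=W_{T,b}\in\fE^k$ for some $k\geq12$, and let $p=p[W]$. By \ref{R2}, \ref{R3} and the mean value theorem, $R[W]\in\fE^{k+1}$. By \ref{R1}, $|p|(t)\to0$ as $t\to\infty$.

Take $\beta\geq\max(\beta_k,\beta_{k+1})$. Then \ref{F3} holds for both indices $k$ and $k+1$ on some half-line $[T',\infty)$. There we have
$$
W=\cF_p\big(R[W]-\beta\jD^{-1}W\big),
$$
and the right-hand side is continuous and $O(e^{-\mu t})$ in $X^{k+1}$. On $[T,T']$, the same regularity follows from \ref{F1} with $\beta=0$, since $\delta_0$ does not depend on $k$. Thus $W\in\fE^{k+1}$, and we conclude by induction.
\end{proof}

\subsection{Proof of the Main Results}

\begin{proof}[Proof of Theorem \ref{Main2}]
Define $U_{T,b}(t)=\bar U(t)+\Psi_t^{-1}(W_{T,b}(t))$. It solves \eqref{EQ} by Proposition \ref{Reduced}.

\smallskip\noindent\textbf{Decay.}
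The map $\Psi_t^{-1}$ is regular from $X^{s+1}$ to $Y^{s+1}\subset H^s$ and vanishes at $0$. Hence \eqref{Decay} follows from Proposition \ref{Fixed}.

\smallskip\noindent\textbf{Embedding.}
The map $b\mapsto U_{T,b}(T)$ is $C^1$ into $Y^{12}\subset H^{11}$. It has a smooth left inverse on a neighborhood of its image, namely
$$
U\longmapsto\Big(\Pi_j\big[\Psi_T(U-\bar U(T))(\cdot+\xi_j(T))\big]\Big)_{1\leq j\leq N}.
$$
It is therefore an embedding.

\smallskip\noindent\textbf{Classification.}
Let $U$ be a multi-soliton of rate $\mu$. For large $t$, the function $W=\Psi_t(U-\bar U)$ is defined, solves \eqref{EQ_Red}, and is $O(e^{-\mu t})$ in $Y^{13}\subset X^{12}$. By the equation, $\pt W$ is $O(e^{-\mu t})$ in $X^{11}$. The restriction of $W$ to $[T,\infty)$ thus satisfies
$$
\|W\|_{\fW}+|\pi W|\lesssim e^{-\mu T}.
$$
The radii $\rho,\varepsilon$ do not depend on $T$. So for all large $T$, Proposition \ref{Fixed} gives $W=W_{T,b}$, with $b=\pi W$.
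\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
By Proposition \ref{Dichotomy}, there is a nonresonant $\mu'\in(\mu,\mu_0)$. Apply Theorem \ref{Main2} with the rate $\mu'$, and take $U=U_{T_0,0}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
Suppose that no $L_j$ has an eigenvalue with negative real part. Then every $\mu>0$ is nonresonant, and $d(\mu)=0$. Two multi-solitons have a common rate $\mu\in(0,\mu_0)$, so both equal $U_{T,0}$ on $[T,\infty)$ for large $T$.

Otherwise, $d(\mu)\geq1$ for all small nonresonant $\mu$. Let $W=W_{T,b}$ and $W'=W_{T,b'}$, with $b\neq b'$. Then
$$
\cP_{p[W]}(W-W')=\Gamma_{p[W]-p[W']}W'+R[W]-R[W'].
$$
Since $W'$ is smooth, the right-hand side is bounded in $X^{12}$ by $C\|W-W'\|_{12}$ at each time. If $W$ and $W'$ agreed at some time, then \ref{F1} and Gr\"onwall's lemma would make them agree at time $T$, contradicting $b\neq b'$. Hence uniqueness fails.

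For the last assertion we use the spectral stability theorem of Pego--Sun \cite[Section 3]{PS}. It states that, for the classical solitary waves of sufficiently small amplitude, the linearized operator in the good unknown has spectrum $i\R$ in the space of pairs $(\eta_1,\phi_1)$ with
$$
\int\big(\eta_1^2+\phi_1\,D\tanh D\,\phi_1\big)\,\dd x<\infty .
$$
With $W=(\eta_1,\px\phi_1)$, and after a change of units, this is the operator $L_j$ on $X^0\supset H^\infty$. Waves traveling to the left are covered by reflection.
\end{proof}

\appendix

\section{The Smoothing Part of the Dirichlet--Neumann Operator}\label{App}

We prove Lemma \ref{Smoothing}. By density and \ref{DN1}, we may assume that $v\in H^\infty$.

\smallskip\noindent\textbf{Step 1: An Integral Identity.}
The complex velocity $f=\Phi_x-i\Phi_y$ is holomorphic, smooth up to the boundary, and tends to zero at infinity. It is real on the bottom. By reflection, it extends to the region between the curves
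$$
z(x)=x+i\eta(x),\qquad z^*(x)=x-i(2+\eta(x)).
$$
Set $Z=f(z)z_x=v-iG$. Cauchy's formula at the boundary point $z(x)$, multiplied by $z_x(x)$, reads
\begin{equation}\label{Cauchy}
\pi iZ(x)=\mathrm{p.v.}\!\int\frac{z_x(x)\,Z(y)}{z(x)-z(y)}\,\dd y-\int\frac{z_x(x)\,\overline{Z(y)}}{z(x)-z^*(y)}\,\dd y .
\end{equation}
The two kernels equal $(x-y)^{-1}+k_1$ and $(x-y+2i)^{-1}+k_2$, where
$$
k_l=\px\log(1+ig_l),\qquad g_1=\frac{\eta(x)-\eta(y)}{x-y},\qquad g_2=\frac{\eta(x)+\eta(y)}{x-y+2i}.
$$

Let $\mathsf H=-i\,\mathrm{sgn}D$. Convolution with $\mathrm{p.v.}\,x^{-1}$ is $\pi\mathsf H$, and convolution with $(x+2i)^{-1}$ is $\pi(\mathsf H-i)e^{-2|D|}$. Also $(1-e^{-2|D|})\mathsf H=(1+e^{-2|D|})\cH_0$. The real part of \eqref{Cauchy} is therefore
\begin{equation}\label{S_Formula}
\pi\big(1+e^{-2|D|}\big)S[\eta]v=\mathrm{Re}\int\big(k_1(x,y)Z(y)-k_2(x,y)\overline{Z(y)}\big)\,\dd y .
\end{equation}

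\smallskip\noindent\textbf{Step 2: Kernel Estimates.}
For each integer $r\geq0$, we claim that $\|\px^rg_l\|_{L^2(\R^2)}\lesssim\|\eta\|_{H^{r+1}}$. For $g_2$, and for $g_1$ on $|x-y|\geq1$, this follows from the Leibniz rule, since $\langle x-y\rangle^{-1}$ is square integrable in $x-y$. For $g_1$ on $|x-y|\leq1$, apply Minkowski's inequality to
$$
\px^rg_1=\int_0^1\theta^r\,(\px^{r+1}\eta)\big(y+\theta(x-y)\big)\,\dd\theta .
$$

The values of $1+ig_l$ lie in a compact subset of $\mathbb C\setminus(-\infty,0]$ that depends only on the admissible set. Indeed, $g_1$ is real and bounded. The number $1+ig_2$ is a quotient of two points of the upper half-plane, which have the same real part and imaginary parts bounded above and below.

We may thus apply Moser's inequality in $x$, for each fixed $y$, and then integrate in $y$. This gives
$$
\|\px^rk_l\|_{L^2(\R^2)}\lesssim\|\px^{r+1}g_l\|_{L^2(\R^2)}\lesssim\|\eta\|_{H^{r+2}} .
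$$
Hence $k_1,k_2$ define Hilbert--Schmidt operators from $L^2$ to $H^\sigma$, with norms $\lesssim\|\eta\|_{H^{\sigma+2}}$. By \ref{DN1}, the map $v\mapsto Z$ is bounded on $L^2$. Since $1+e^{-2|D|}$ is invertible on $H^\sigma$, the lemma follows from \eqref{S_Formula}.\qed

\end{document}
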